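# Derivation of the Drift and Heat Flux of an Adiabatic Piston between Maxwellian Gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the long-time behavior of a heavy piston that separates two infinite ideal gases with equal pressures and different temperatures. The dynamics is Newtonian and all recollisions are kept. For every sufficiently large fixed mass $M$, the piston almost surely moves toward the hot gas and carries heat to the cold one. As $t\to\infty$, both rates agree with the predictions of kinetic theory [10, 11] up to a relative error $O(M^{-1/2}\log^{3/2}M)$. These predictions had been proved only for times polynomial in $M$, and under a velocity cutoff that excludes Maxwellian gases [4]. The derivation builds on the Markov approximation of [6, 7], which we make uniform in time.

## 1. Introduction

Consider a cylinder of gas divided in two by a movable piston with no internal degrees of freedom. Thermostatics predicts that the two pressures equalize, but it does not determine the temperatures [2]. Feynman argued that the thermal agitation of such an "adiabatic" piston conducts heat [9], and Lieb included the question in his list of open problems in statistical mechanics [14]. The goal of this paper is to derive the effect from Newton's equations when both gases are infinite.

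This version of the problem was studied by Piasecki, Gruber and Frachebourg [10, 11, 16] with a linear Boltzmann equation, that is, by neglecting recollisions. Take atoms of unit mass, set $k_B=1$, and let the gases have pressure $p$ and temperatures $T_L,T_R$. For a piston of large mass $M$, they predict that its position $Q(t)$ and the heat $H(t)$ received by the left gas satisfy

$$
\frac{Q(t)}{t}\simeq\sqrt{\frac\pi8}\;\frac{\sqrt{T_R}-\sqrt{T_L}}{M},
\qquad
\frac{H(t)}{t}\simeq\sqrt{\frac8\pi}\;p\;\frac{\sqrt{T_R}-\sqrt{T_L}}{M}.
\tag{1.1}
$$

Chernov [4] proved the analogue of (1.1) for gases whose speeds are bounded away from zero and infinity, up to times $M^k$ with $k$ fixed. In that regime there are, with high probability, no recollisions at all. He left open both the removal of the cutoff and the extension to all times.

Other rigorous results do not cover the problem. The hydrodynamic limit of [5] uses the same cutoff and does not resolve velocities of order $1/M$. The one-dimensional results of [12, 18, 19, 20] concern a single gas in equilibrium. The drift obtained in [1] is for a rod in a planar gas, where atoms can escape sideways.

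In the following, we prove (1.1) for Maxwellian gases, with $t\to\infty$ taken *first* and $M$ fixed (Theorem 2.1 and Corollary 3.1).

The starting point is the method of Dürr, Goldstein and Lebowitz [7], in the form given by Dobson, Legoll, Lelièvre and Stoltz [6]. The mechanical process is compared with a Markov jump process, and the error is split into two parts. One is a mismatch of jump rates. The other is the momentum carried by slow atoms, which telescopes over the collisions of each atom and is therefore controlled by the number of *first* collisions.

In [6, 7] this comparison stops when the heavy particle becomes fast. Over an infinite time interval that will happen, and out of equilibrium there is no known invariant measure with which to control it. We therefore compare generators rather than paths, and add two deterministic estimates. The first is a truncated energy that no recollision can increase. The second shows that the wake left by the piston is dissipative on average.

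The model and the main theorem are given in Section 2, and Section 3 treats Maxwellian gases. The proof is carried out in the Appendices.

## 2. A piston between two ideal gases

### 2.1. The mechanical process

For a flat piston in a straight cylinder only the axial coordinates matter, so we work on the line. The piston has mass $M>1$, position $Q(t)$ with $Q(0)=0$, and right-continuous velocity $V(t)$ with $V(0)$ deterministic. The atoms have unit mass and do not interact with one another.

We index the two gases by $i\in\{L,R\}$ and set $e_L=1$, $e_R=-1$. On side $i$ we use *oriented* velocities: $w=e_iv$ for an atom of velocity $v$, and $W=e_iV$ for the piston. A collision then requires $w>W$. With $\kappa=2/(M+1)$, so that $M\kappa=2-\kappa$, the elastic collision rule is

$$
W'=W+\kappa(w-W),\qquad w'=W-(1-\kappa)(w-W).
\tag{2.1}
$$

In particular,

$$
w'<W<W'<w,\qquad M(W'-W)=w-w'.
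\tag{2.2}
$$

Between collisions all velocities are constant.

The initial distances $y>0$ to the origin and the velocities $w$ of the atoms form two independent Poisson fields with intensities $dy\,f_i(w)\,dw$. Set

$$
\Phi_k^i=\int_0^\infty w^kf_i(w)\,dw,\qquad \Phi_k=\Phi_k^L+\Phi_k^R .
$$

We make two hypotheses.

- **(H1)** There are $C_0,c_0>0$ such that $0\le f_i(w)\le C_0e^{-c_0w^2}$.
- **(H2)** The pressures are equal and positive: $2\Phi_2^L=2\Phi_2^R=p>0$.

The resulting *mechanical process* is almost surely defined for all times (Appendix E). The heat $H(t)$ is the kinetic energy gained by the left gas during $[0,t]$, plus the work $pQ(t)$ done by that gas.

### 2.2. Gases with a velocity cutoff

The *Markov approximation* is the process in which $V$ jumps according to (2.1), on each side, at rate $(w-W)_+f_i(w)\,dw$. Its behavior for large $M$ is described by the constants

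$$
T_*=\frac{\Phi_3}{2\Phi_1},\quad
U=\frac{(\Phi_0^L-\Phi_0^R)\,\Phi_3}{4\Phi_1^2},\quad
J=\frac{2(\Phi_1^L\Phi_3^R-\Phi_1^R\Phi_3^L)}{\Phi_1},\quad
\sigma^2=\frac{\Phi_3}{4\Phi_1^2}.
\tag{2.3}
$$

Suppose that the $f_i$ are even and vanish outside $v_{\min}<|w|<v_{\max}$, with $v_{\min}>0$. Chernov [4] considers this Markov process reflected at a small fixed speed. He shows that its stationary mean velocity, mean square velocity and heat flux are $U/M$, $T_*/M$ and $J/M$, up to $O(M^{-2})$. He also shows that it coincides with the mechanical process up to time $M^k$ with high probability.

Without the cutoff the two processes do not coincide. Slow atoms recollide, and the piston leaves a wake from which some incoming velocities are missing.

### 2.3. Gases without a cutoff

Set $\varepsilon=(\log M/M)^{1/2}$, so that $\varepsilon^3\ll1/M$.

**Theorem 2.1.** *Assume (H1) and (H2). There are constants $M_0$ and $C$, depending only on $f_L$ and $f_R$, such that (i)–(iii) hold for every $M\ge M_0$.*

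*(i) For every $V(0)$, almost surely,*

$$
\limsup_{t\to\infty}\left(\left|\frac{Q(t)}t-\frac UM\right|+\left|\frac{H(t)}t-\frac JM\right|\right)\le C\varepsilon^3 .
$$

*(ii) Let $\zeta$ be a centered Gaussian variable of variance $T_*$, and let $F$ be $1$-Lipschitz with $|F|\le1$. For every $V(0)$, almost surely,*

$$
\limsup_{t\to\infty}\left|\frac1t\int_0^tF\big(\sqrt M\,V(s)\big)\,ds-\mathbb EF(\zeta)\right|\le\frac{C\log M}{\sqrt M}.
$$

*(iii) If $V(0)=0$, then for all $t\ge0$,*

$$
\mathbb E\,|Q(t)-Ut/M|\le C\big(\varepsilon^3t+\sqrt t+M\varepsilon\big).
$$

*(iv) If $V(0)=0$ and $M\to\infty$, the process $Q(M^2\tau)/M$ converges in law, uniformly on compact intervals of $\tau$, to $U\tau+\sigma B(\tau)$. Here $B$ is a standard Brownian motion.*

Thus the drift competes with diffusion at times of order $M^2$, and when $U\neq0$ it dominates at all later times.

The proof is organized around Proposition A.3, which compares the mechanical process with the Markov approximation uniformly in time. Appendix B deduces the theorem from it. Appendix C shows that the piston is rarely fast, and Appendix D uses this to prove the proposition.

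### 2.4. Generalizations and limitations

Hypothesis (H2) is essentially a choice of frame. Let the gases have nonzero densities $\tilde f_L(v),\tilde f_R(v)$ in the laboratory frame, satisfying (H1). By continuity there is a velocity $u_0$ with

$$
\int(v-u_0)_+^2\,\tilde f_L(v)\,dv=\int(u_0-v)_+^2\,\tilde f_R(v)\,dv .
$$

If the common value is positive, as it always is for Maxwellians, Theorem 2.1(i) applies in the frame moving with velocity $u_0$. It gives the drift $u_0+U/M+O(\varepsilon^3)$ for arbitrary pressures, with $U$ computed in that frame.

We do not prove that $Q(t)/t$ converges at fixed $M$. We prove that all its limit points lie within $C\varepsilon^3$ of $U/M$. This error is larger than the $O(M^{-2})$ obtained in [4] under the cutoff. The finite cylinder is not treated.

## 3. Application to Maxwellian gases

Let $f_i(w)=(p/T_i)(2\pi T_i)^{-1/2}e^{-w^2/2T_i}$. Then

$$
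\Phi_0^i=\frac p{2T_i},\qquad \Phi_1^i=\frac p{\sqrt{2\pi T_i}},\qquad \Phi_3^i=\frac{2p\sqrt{T_i}}{\sqrt{2\pi}} .
$$

Substituting in (2.3) gives the following.

**Corollary 3.1.** *For Maxwellian gases at pressure $p$, Theorem 2.1 holds with*

$$
U=\sqrt{\frac\pi8}\big(\sqrt{T_R}-\sqrt{T_L}\big),\qquad
J=\sqrt{\frac8\pi}\,p\,\big(\sqrt{T_R}-\sqrt{T_L}\big),
$$

$$
T_*=\sqrt{T_LT_R},\qquad
\sigma^2=\sqrt{\frac\pi2}\,\frac{T_LT_R}{p(\sqrt{T_L}+\sqrt{T_R})}.
$$

*In particular, if $T_L<T_R$ and $M$ is large enough, then almost surely*

$$
\liminf_{t\to\infty}\frac{Q(t)}t>0,\qquad \liminf_{t\to\infty}\frac{H(t)}t>0 .
$$

The piston therefore moves toward the hot gas with no pressure difference to drive it, and it conducts heat at a positive rate forever.

## Appendix A. The long-time limit

From now on $M$ is large, and $c,C$ denote positive constants depending only on $f_L,f_R$. Inside time integrals we omit the argument of $V$, $W$ and other processes. We write $Q^*(t)=\max_{s\le t}|Q(s)|$.

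### A.1. Rate of first collisions

A collision is a *first collision* if the atom has not met the piston before, and a *recollision* otherwise. Define

$$
A_i(t)=\sup_{0\le s<t}\frac{e_i(Q(t)-Q(s))}{t-s}\ \ge\ W(t-).
$$

A first collision at time $t$ requires $w\ge A_i(t)$. The slower velocities form the wake. The next lemma is the running-maximum identity familiar from ballot theorems [21].

**Lemma A.1.** *For all $w\in\mathbb R$ and $t\ge0$,*

$$
\int_0^t(w-W)\,\mathbf 1_{\{A_i\le w\}}\,ds=R_w(t):=\max_{s\le t}\big(ws-e_iQ(s)\big),
\tag{A.1}
$$

$$
\int_0^t(W-w)\,\mathbf 1_{\{A_i>w\}}\,ds\ge0 .
\tag{A.2}
$$

*Proof.* The function $ws-e_iQ(s)$ equals its running maximum exactly when $A_i(s)\le w$. Almost everywhere on that set, the two locally Lipschitz functions have the same derivative $w-W$. Off that set, $R_w$ is locally constant. This gives (A.1). The left side of (A.2) is then $R_w(t)-(wt-e_iQ(t))\ge0$. ∎

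For a Borel function $G(W,w)$ on $\{w>W\}$, let $S_i[G](t)$ be the sum of $G$ over the first collisions on side $i$ up to time $t$, evaluated at the incoming velocities. We use the filtration generated by the times, sides and velocities of the first collisions. These data determine the path of the piston.

**Lemma A.2.** *Suppose that $|G(W,w)|\le C_G(1+|w|)^k$ for some $C_G$ and $k$. Then*

$$
N(t)=S_i[G](t)-\int_0^t\!\!\int G(W,w)\,(w-W)\,\mathbf 1_{\{A_i\le w\}}f_i(w)\,dw\,ds
\tag{A.3}
$$

*is a square-integrable martingale. Its bracket $\langle N\rangle$ is the integral in (A.3) with $G^2$ in place of $G$. Almost surely, $N(t)=o(t+Q^*(t))$.*

*Proof.* Add an atom $(y,w)$ on side $i$ to a given configuration. The motion is unchanged until the first time at which $R_w$ reaches $y$, and the added atom has its first collision at that time. The image of $dy$ under this hitting time is $dR_w$.

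The Mecke formula [13, Theorem 4.1] computes the expectation of a sum over a Poisson field by adding one point and integrating against the intensity. Apply it to a nonnegative predictable function, whose value at the collision depends only on the strict past. By (A.1), the first collisions have the compensator appearing in (A.3).

Since $R_w(t)\le|w|t+Q^*(t)$, the bracket is at most a constant times $t+Q^*(t)$. This is integrable by Appendix E. Finally, a square-integrable martingale converges on $\{\langle N\rangle_\infty<\infty\}$ and is $o(\langle N\rangle_t)$ on the complement [15, Section 2.6]. ∎

### A.2. A Markov approximation valid for all times

For a nonnegative nondecreasing process $Z$, let $\|Z\|$ be the smallest $a\in[0,\infty]$ with the following properties:

- $\limsup_{t\to\infty}Z(t)/t\le a$ almost surely;
- in the case $V(0)=0$, also $\mathbb EZ(t)\le at$ for all $t$.

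This quantity is monotone and subadditive in $Z$.

Let $\lambda=K\varepsilon$, where $K\ge16$ is a constant fixed in Appendix C.3, and let $\chi=\mathbf 1_{\{|V|\le2\lambda\}}$. For two processes we write $X\approx Y$ if

$$
|X(t)-Y(t)|\le Z(t)+CM\lambda\quad\text{for all }t,\qquad\text{with }\|Z\|\le C\lambda^3 .
$$

Call $\varphi\in C^1(\mathbb R)$ *admissible* if $|\varphi'(y)|\le1+|y|$. Let $X_i[\varphi](t)$ be the sum of $M(\varphi(V')-\varphi(V))$ over *all* collisions on side $i$ up to time $t$, where $V'=e_iW'$. Its counterpart for the Markov approximation is

$$
\mathcal L_i\varphi(V)=M\int\big(\varphi(V')-\varphi(V)\big)(w-W)_+f_i(w)\,dw .
$$

Let $N_i[\varphi]$ be the martingale (A.3) for the function

$$
G_\varphi(W,w)=\mathbf 1_{\{|W|\le2\lambda\}}\,M\big(\varphi(V')-\varphi(V)\big).
$$

By (2.1) and (2.2), $|G_\varphi|\le C(w-W)(1+|w|)\mathbf 1_{\{|W|\le2\lambda\}}$, so Lemma A.2 applies.

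**Proposition A.3.** *For every admissible $\varphi$, we have $N_i[\varphi](t)=o(t)$ almost surely, and*

$$
X_i[\varphi](t)\approx\int_0^t\chi\,\mathcal L_i\varphi(V)\,ds+N_i[\varphi](t).
\tag{A.4}
$$

*Moreover,*

$$
X_L[\varphi]+X_R[\varphi]\approx0,\qquad Q(t)\approx\int_0^t\chi V\,ds,\qquad t\approx\int_0^t\chi\,ds .
\tag{A.5}
$$

*For $\varphi(V)=V$, we have $|\langle N_i[\varphi]\rangle_t-4\Phi_3^it|\le Z(t)$ with $\|Z\|\le C\lambda$.*

## Appendix B. Drift and heat flux from the Markov approximation

We deduce Theorem 2.1 from Proposition A.3. The moment computations below are those of [4, 11]. The proposition is what allows us to use them for the mechanical process.

For $|V|\le2\lambda$, (H1) gives

$$
\int(w-W)_+^2f_i\,dw=\Phi_2^i-2\Phi_1^iW+\Phi_0^iW^2+O(\lambda^3),
\qquad
\int(w-W)_+^3f_i\,dw=\Phi_3^i+O(\lambda).
$$

We use repeatedly that $\kappa\le C\lambda^2$. Set $\gamma=4\Phi_1$, $\delta=\Phi_0^L-\Phi_0^R$, $\mathcal L=\mathcal L_L+\mathcal L_R$, and $I_k(t)=\int_0^t\chi V^k\,ds$. For $\varphi_1=V$ and $\varphi_2=V^2/2$, write $N_k=N_L[\varphi_k]+N_R[\varphi_k]$.

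### B.1. Energy balance

The jump of $M\varphi_2$ is $(2-\kappa)(w-W)\big(W+\frac\kappa2(w-W)\big)$. Hence, for $|V|\le2\lambda$,

$$
\mathcal L_i\varphi_2=pW-4\Phi_1^iV^2+\frac{2\Phi_3^i}M+O(\lambda^3).
\tag{B.1}
$$

The terms $pW$ cancel between the two sides. By (A.4) and (A.5),

$$
I_2(t)\approx\frac{T_*t}M+\frac{N_2(t)}\gamma .
\tag{B.2}
$$

Since $H=pQ-X_L[\varphi_2]$ and $Q\approx I_1$, we also get

$$
H(t)\approx4\Phi_1^LI_2(t)-\frac{2\Phi_3^Lt}M-N_L[\varphi_2](t)
\approx\frac{Jt}M+\frac{\Phi_1^L}{\Phi_1}N_2(t)-N_L[\varphi_2](t).
\tag{B.3}
$$

### B.2. Momentum balance

The jump of $M\varphi_1$ is $e_i(2-\kappa)(w-W)$. By (H2), for $|V|\le2\lambda$,

$$
\mathcal L\varphi_1=-\gamma V+2\delta V^2+O(\lambda^3).
\tag{B.4}
$$

Thus $\gamma I_1\approx2\delta I_2+N_1$. Together with (B.2), this gives

$$
Q(t)\approx\frac{Ut}M+\frac{N_1(t)}\gamma+\frac{2\delta}{\gamma^2}N_2(t).
\tag{B.5}
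$$

All the martingales are $o(t)$, so (B.3) and (B.5) prove (i). The formulas for the jumps give $\langle N_1\rangle_t\le Ct$ and $\langle N_2\rangle_t\le C\lambda^2t$. With (B.5), this proves (iii).

### B.3. Fluctuations

Put $t=M^2\tau$ in (B.5) and divide by $M$. On a compact interval of $\tau$, the expected supremum of the error is $O(M\lambda^3+\lambda)$, which tends to zero. By Doob's inequality, the contribution of $N_2$ is $O(\lambda)$.

The martingales $N_L[\varphi_1]$ and $N_R[\varphi_1]$ have no common jumps. By Proposition A.3, the bracket of $N_1(M^2\tau)/(\gamma M)$ is therefore continuous and converges in $L^1$ to $4\Phi_3\tau/\gamma^2=\sigma^2\tau$. The expected sum of the fourth powers of its jumps is $O(M^{-2})$, so its largest jump tends to zero in $L^2$. Under these conditions a martingale converges in law to $\sigma B$ [8, Theorem 7.1.4]. This proves (iv).

For (ii) we use Stein's equation. By [3, Lemma 2.4] and scaling, there is a solution $k$ of

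$$
T_*k'(x)-xk(x)=F(x)-\mathbb EF(\zeta)
$$

for which $|k|$, $|k'|$ and the Lipschitz constant of $k'$ are at most some $C_1=C_1(T_*)$. Define $\varphi$ by $\varphi'(V)=k(\sqrt MV)/C_1$. It is admissible, $|\varphi''|\le\sqrt M$, and $\varphi''$ is $M$-Lipschitz. Taylor's formula and (B.4) give, for $|V|\le2\lambda$,

$$
\mathcal L\varphi=-\gamma V\varphi'+\frac{2\Phi_3}M\varphi''+O(\lambda^2)
=\frac{\gamma}{C_1\sqrt M}\Big(F(\sqrt MV)-\mathbb EF(\zeta)\Big)+O(\lambda^2).
$$

By (A.4) and (A.5), every limit point of $t^{-1}\int_0^t\chi\,\mathcal L\varphi\,ds$ is $O(\lambda^3)$, and the factor $\chi$ may be removed from the average of $F$ at cost $O(\lambda^3)$. Since $\sqrt M\lambda^2\le C\log M/\sqrt M$, this proves (ii).

## Appendix C. Recollisions cannot keep the piston fast

This appendix replaces the stopping time of [6]. Fix a level $r\in[\lambda/2,\lambda]$ and set

$$
h=(M\log M)^{-1/2},\qquad \psi(y)=\tfrac12(y-r)_+^2,\qquad b=(|V|-r)_+ .
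$$

Let $m_y(t)$ be the amount of time in $[0,t]$ during which $|V|>y$. Until $K$ is chosen, all constants are independent of $K$, provided that $M$ is large enough.

### C.1. A truncated energy

For a collision, define the *gain* and the *loss* by

$$
g=M\big(\psi(W')-\psi(W)\big)+\psi(w'),\qquad \ell=M\big(\psi(-W)-\psi(-W')\big).
$$

Both are nonnegative. Define $G=0$ for $w\le0$. For $w>0$, define

$$
G=2w\theta+12\kappa w^2\mathbf 1_E,\qquad \theta=(W-r)_+-\min\{(-W-r)_+,\,2w\},
$$

where $E=\{|W|>r\}\cup\{W'>r\}$. Note that $|G|\le Cw^2$ on $\{w>W\}$.

**Lemma C.1.** *At every collision, $g\le\psi(w)$ and $g-\ell\le G$. Moreover, $g=0$ unless $W'>r$.*

*Proof.* Suppose first that $W\ge r$. Put $a=w-r>b$ and $z=2b+\kappa(a-b)$, so that $w'-r=z-a$. The collision conserves $M(W-r)^2+(w-r)^2$. Hence

$$
g=\tfrac12\big(a^2-(a-z)_+^2\big)\le\min\{\psi(w),\,az\},\qquad az\le2wb+\kappa w^2 .
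$$

Suppose next that $W<r$. Then $\psi(w')=0$ and $W'-r\le\kappa(w-r)$. Hence

$$
g=M\psi(W')\le M\kappa^2\psi(w)\le\min\{\psi(w),\,\kappa w^2\},
$$

because $M\kappa^2\le\min\{1,2\kappa\}$. This proves the statements on $g$. In particular, $g-\ell\le0=G$ when $w\le0$.

It remains to bound $\ell$ from below when $W<-r$ and $w>0$. Put $b'=\min\{b,2w\}$. Since $w-W\ge w+b'$,

$$
\ell=M\int_0^{\kappa(w-W)}(b-y)_+\,dy\ \ge\ M\int_0^{\kappa(w+b')}(b'-y)\,dy .
$$

The last expression equals $(2-\kappa)\big[(w+b')b'-\frac\kappa2(w+b')^2\big]$, which is at least $2wb'-11\kappa w^2$. Combining the bounds gives $g-\ell\le G$. ∎

Define

$$
\mathcal E(t)=M\psi(V(t))+M\psi(-V(t))+\sum_j\psi(w_j(t)),
$$

where the sum runs over the atoms that have already collided. A first collision changes $\mathcal E$ by $g-\ell$. A recollision changes it by $g-\psi(w)-\ell\le-\ell$, so *no recollision increases $\mathcal E$*. It follows that

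$$
0\le\mathcal E(t)\le\mathcal E(0)+\sum_iS_i[G](t),
\tag{C.1}
$$

$$
\mathcal E(t)+\sum\ell\le\Gamma(t):=\mathcal E(0)+\sum_iS_i[g](t).
$$

Here and below, an unlabelled sum runs over all collisions up to time $t$.

The sum of $M(\psi(W')-\psi(W))-\ell$ telescopes to at most $\frac12Mb(t)^2\le\mathcal E(t)$. Adding $2\sum\ell$, we obtain

$$
Mb(t)^2\le2\Gamma(t),\qquad \sum M\int_W^{W'}(|y|-r)_+\,dy\le2\Gamma(t).
\tag{C.2}
$$

### C.2. The wake is dissipative

Define

$$
d_i=\int_0^\infty\Big[w|V|\min\{b,w\}\,\mathbf 1_{\{A_i\le w\}}+w^2(w-r)_+\,\mathbf 1_{\{A_i>w\}}\Big]f_i(w)\,dw,
$$

and let $D_r(t)=\int_0^t(d_L+d_R)\,ds$. The first term in $d_i$ is the friction due to the atoms that are present. The second accounts for those that are missing.

Choose $w_i>0$ such that $f_i$ has positive mass on both $(0,w_i)$ and $(w_i,\infty)$. For small $r$,

$$
d_i\ge c|V|\min\{b,1\}\ \text{ if }A_i\le w_i,\qquad d_i\ge c\ \text{ if }A_i>w_i .
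\tag{C.3}
$$

**Lemma C.2.** *For all $t$,*

$$
\Big|Q(t)-\int_0^tV\,\mathbf 1_{\{|V|\le2r\}}\,ds\Big|\le\frac{C D_r(t)}r ,
\tag{C.4}
$$

$$
D_r(t)\le2\mathcal E(0)+2N(t)+C\kappa\,m_{r-h}(t)+CM^{-5}t ,
\tag{C.5}
$$

*where $N$ is the sum over both sides of the martingales (A.3) for $G$.*

*Proof.* By (A.2) with $w=w_i$, we have $e_iQ(t)\ge\int_0^tW\mathbf 1_{\{A_i\le w_i\}}\,ds$. Hence

$$
e_i\Big(Q(t)-\int_0^tV\mathbf 1_{\{|V|\le2r\}}\,ds\Big)\ge-\int_0^t\Big(|V|\mathbf 1_{\{|V|>2r,\,A_i\le w_i\}}+2r\mathbf 1_{\{A_i>w_i\}}\Big)ds .
$$

By (C.3), the right side is at least $-CD_r(t)/r$. Using both values of $i$ gives (C.4).

To prove (C.5), we bound the compensator of $S_i[G]$. Let $\eta=\operatorname{sign}(W)\,b$. For $w>\max\{W,0\}$,

$$
(w-W)\,2w\theta\le2w^2\eta-2w|V|\min\{b,w\}.
\tag{C.6}
$$

Both sides vanish if $|W|\le r$. If $W>r$, or if $W<-r$ and $b\le2w$, the left side equals $2w^2\eta-2w|V|b$. If $W<-r$ and $b>2w$, it equals $-4w^2(w+|V|)\le-2w^2b-2w^2|V|$. This proves (C.6).

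Next consider the term $12\kappa w^2(w-W)\mathbf 1_E$.

- If $b\ge w$, then $W\le-w$. The term is at most $24\kappa w^2|V|\le w|V|\min\{b,w\}$.
- If $b<w$, then $w-W\le2w+1$. On $E$, either $|V|>r-h$ or $2w+1>h/\kappa$.

Since $h/\kappa\ge\frac12(M/\log M)^{1/2}$, (H1) shows that the compensator of $S_i[G]$ is at most

$$
\int_0^\infty\!\!\int_0^t\mathbf 1_{\{A_i\le w\}}\big[2w^2\eta-w|V|\min\{b,w\}\big]\,ds\,f_i(w)\,dw+C\kappa\,m_{r-h}(t)+M^{-5}t .
\tag{C.7}
$$

We now remove the indicator from the term $2w^2\eta$. Since $\eta\ge W-r$, (A.2) gives

$$
\int_0^t\eta\,\mathbf 1_{\{A_i>w\}}\,ds\ge(w-r)\int_0^t\mathbf 1_{\{A_i>w\}}\,ds .
\tag{C.8}
$$

We use this directly for $w\ge r$. For $0<w<r$, we apply it at $w_i>r$ instead and obtain

$$
\int_0^t\eta\,\mathbf 1_{\{A_i>w\}}\,ds\ge-\int_0^tb\,\mathbf 1_{\{A_i\le w_i\}}\,ds\ge-\frac Cr\int_0^td_i\,ds .
$$

The last step uses (C.3) and $b\le|V|\min\{b,1\}/r$. These small values of $w$ have total weight $\int_0^r2w^2f_i\,dw\le Cr^3$. The double integral in (C.7) is therefore at most

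$$
p\int_0^t\eta\,ds-(1-Cr^2)\int_0^td_i\,ds .
$$

The function $\eta$ has opposite signs on the two sides, so the first terms cancel when we sum over $i$. Inserting the result in (C.1) and taking $Cr^2\le1/2$ gives (C.5). ∎

### C.3. Iteration over levels

**Lemma C.3.** *Almost surely, $Q^*(t)=O(t)$. For a suitable $K$ and for $r=\lambda$,*

$$
\|m_{\lambda-h}\|+\|D_\lambda\|+\|\Gamma\|\le CM^{-3}.
\tag{C.9}
$$

*Proof.* By (C.4), (C.5) and Lemma A.2, $Q^*(t)\le O(t)+o(t+Q^*(t))$. Hence $Q^*(t)=O(t)$. Every martingale of Lemma A.2 is therefore $o(t)$, and it has mean zero. Since $\mathcal E(0)=0$ when $V(0)=0$, (C.5) gives

$$
\|D_r\|\le C\kappa\|m_{r-h}\|+CM^{-5}.
\tag{C.10}
$$

By (C.3), $D_r\ge c\,rh\,m_{r+h}$, and $rh\ge K/(2M)$. Thus, for all $r\in[\lambda/2,\lambda]$,

$$
\|m_{r+h}\|\le\frac{C_2}K\big(\|m_{r-h}\|+M^{-4}\big),
$$

with $C_2$ independent of $K$. Fix $K=\max\{16,\,3C_2\}$.

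We iterate in the manner of De Giorgi over the levels $r=\lambda-2nh$, for $1\le n\le\lfloor\lambda/4h\rfloor$. There are $\lfloor\frac K4\log M\rfloor\ge3\log M$ such levels, and $\|m_y\|\le1$ for every $y$. Hence $\|m_{\lambda-h}\|\le2M^{-3}$. The bound on $D_\lambda$ follows from (C.10).

Finally, take $r=\lambda$. If $g\ne0$ then $W'>\lambda$, which forces $w>0$ and $w-W\le2w$. If in addition $|V|\le\lambda-h$, then $2\kappa w>h$. Since $g\le w^2/2$, the compensator of $S_i[g]$ is at most $Cm_{\lambda-h}(t)+M^{-5}t$. This bounds $\|\Gamma\|$. ∎

## Appendix D. Comparing the mechanical process with the Markov approximation

We now prove Proposition A.3, with $r=\lambda$ throughout. As in [6, Appendix D], the error is divided between slow atoms and a mismatch of rates.

### D.1. Splitting the error

Call a collision *regular* if it is a first collision with $|V|\le2\lambda$. The regular collisions contribute exactly $S_i[G_\varphi]$ to $X_i[\varphi]$.

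For any collision, let $j(W,w)$ be $M$ times the length of $[W,W']\cap[-2\lambda,2\lambda]$. We have

$$
1+|y|\le\frac3\lambda(|y|-\lambda)\qquad\text{for }|y|\ge2\lambda .
\tag{D.1}
$$

Hence, for admissible $\varphi$,

$$
M|\varphi(V')-\varphi(V)|\le2j+\frac3\lambda\,M\int_W^{W'}(|y|-\lambda)_+\,dy .
$$

Let $Z_{\rm slow}(t)$ be the sum of $j$ over the irregular collisions up to time $t$. By (C.2),

$$
\big|X_i[\varphi]-S_i[G_\varphi]\big|\le2Z_{\rm slow}+\frac{6\Gamma}\lambda .
\tag{D.2}
$$

### D.2. Slow atoms

**Lemma D.1.** *We have $\|Z_{\rm slow}\|\le C\lambda^3$.*

*Proof.* If $j>0$, then $w>W'>-2\lambda$. In that case,

$$
j\le w-w',\qquad j\le2(w+2\lambda).
\tag{D.3}
$$

The first bound is (2.2). The second follows from $W'-\max\{W,-2\lambda\}\le\kappa(w+2\lambda)$.

Fix an atom, and let $w^{(1)}>w^{(2)}>\cdots$ be its velocities after its successive collisions. Suppose that its last recollision up to time $t$ with $j>0$ is collision number $n$. Use the second bound in (D.3) for that collision, and the first bound for collisions $2,\dots,n-1$. The sum telescopes, so the recollisions of this atom contribute at most

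$$
\big(w^{(1)}-w^{(n-1)}\big)+2\big(w^{(n-1)}+2\lambda\big)\le2\big(w^{(1)}+2\lambda\big).
$$

This bound is known at the time of the first collision. Since $j=0$ when $W>2\lambda$, we conclude that $Z_{\rm slow}\le\sum_iS_i[G_{\rm slow}]$, where

$$
G_{\rm slow}=2(w'+2\lambda)_++j\,\mathbf 1_{\{W<-2\lambda\}}\le4(|w|+2\lambda).
$$

We bound $\int G_{\rm slow}\,(w-W)_+f_i\,dw$ in three cases.

- If $|W|\le2\lambda$, then $G_{\rm slow}\le8\lambda$, and $G_{\rm slow}=0$ unless $w-W<8\lambda$. The integral is at most $C\lambda^3$.
- If $W>2\lambda$, then $w-W\le w$. The integral is at most $C$.
- If $W<-2\lambda$, then $G_{\rm slow}=0$ unless $W'>-2\lambda$, which forces $|W|\le|w|+1$. The integral is again at most $C$.

The compensator of $S_i[G_{\rm slow}]$ is thus at most $C\lambda^3t+Cm_{2\lambda}(t)$. Lemmas A.2 and C.3 complete the proof. ∎

### D.3. Missing collisions

By Lemma A.2, the compensator of $S_i[G_\varphi]$ differs from $\int_0^t\chi\,\mathcal L_i\varphi\,ds$ only through the velocities $W<w<A_i$. For $|V|\le2\lambda$, split this range at $w=2\lambda$. Using (H1) below that value and (D.1) above it, we get

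$$
\int_{W<w<A_i}(w-W)^2(1+|w|)\,f_i(w)\,dw\le C\lambda^3+\frac{C d_i}\lambda .
\tag{D.4}
$$

It follows that

$$
\Big|S_i[G_\varphi](t)-\int_0^t\chi\,\mathcal L_i\varphi(V)\,ds-N_i[\varphi](t)\Big|\le C\lambda^3t+\frac{CD_\lambda(t)}\lambda .
\tag{D.5}
$$

### D.4. End of the proof

By (C.9), the processes $\Gamma/\lambda$, $D_\lambda/\lambda$ and $m_{2\lambda}$ all have norm at most $C\lambda^3$. Thus (D.2), Lemma D.1 and (D.5) prove (A.4). The martingales are $o(t)$ by Lemmas A.2 and C.3.

The sum $X_L[\varphi]+X_R[\varphi]$ equals $M(\varphi(V(t))-\varphi(V(0)))$. By (D.1) and (C.2), it is bounded in absolute value by $CM\lambda+C\Gamma(t)/\lambda$. This gives the first relation in (A.5). The second follows from (C.4), and the third from the bound on $m_{2\lambda}$.

Finally, for $\varphi(V)=V$,

$$
\langle N_i[\varphi]\rangle_t=(2-\kappa)^2\int_0^t\chi\int_{w\ge A_i}(w-W)^3f_i(w)\,dw\,ds .
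$$

By (D.4), the inner integral is $\Phi_3^i+O(\lambda+d_i/\lambda)$ when $\chi=1$. The statement on the bracket now follows from (C.9). This proves Proposition A.3, and with it Theorem 2.1. ∎

## Appendix E. The dynamics exists for all times

With finitely many atoms, the dynamics is a billiard in a polyhedral cone. Such a billiard makes only finitely many reflections [17], and the initial data that lead to simultaneous collisions form a Lebesgue-null set. This null set is invariant under translations and Galilean transformations. It is therefore also null in the atom coordinates when $Q(0)$ and $V(0)$ are prescribed.

Fix $t>0$. For an integer $n\ge1$, keep only the atoms with $y\le n+t\max\{w,0\}$. There are almost surely finitely many of them, and the free trajectory of any other atom stays outside $[-n,n]$ up to time $t$.

Let $\mathcal K_n$ be the sum of $w^2$ over the atoms that are kept. It is a Poisson sum, and by (H1) each of its cumulants is $O(n)$. Hence $\mathbb E\mathcal K_n^k=O(n^k)$ for every $k$, with constants depending on $k$ and $t$.

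In the finite system, conservation of energy gives $V^2\le V(0)^2+\mathcal K_n/M$. If

$$
t^2\big(V(0)^2+\mathcal K_n/M\big)<n^2,
$$

the piston stays in $(-n,n)$ up to time $t$. The finite system then gives the evolution of the infinite one. By Markov's inequality, this condition fails with probability $O(n^{-k})$ for every $k$. The mechanical process is therefore almost surely defined on $[0,t]$, it has finitely many collisions there, and $Q^*(t)$ has finite moments of all orders.
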